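\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\cD{\mathcal D}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Localized ignition of a strongly exothermic viscous gas leads either to slow burning or to permanent detonation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional reactive compressible Navier--Stokes equations with large heat release $q$, for localized data of arbitrary size. We show that if the energy of the disturbance once exceeds a threshold, then the gas detonates for all time: the mean burning rate is at least an explicit fraction of the Chapman--Jouguet speed, and nearly all of the gas overtaken by the leading front is burned. No stability hypothesis is made, and the activation energy may be arbitrarily large. It follows that the mean burning rate of every solution is either $O(1/q)$ or at least of order $\sqrt q$. We also obtain detonation from a blast, from a hot spot at rest, and from a slow flame preceded by a shock. The proof combines a virial identity with a new inequality, by which any rapidly spreading disturbance produces, to leading order, at least as much entropy as a shock of the same mean speed.
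\end{abstract}

\tableofcontents

\section{Introduction}

The mathematical theory of viscous detonations in gas dynamics is a theory of traveling waves and their small perturbations. Texier and Zumbrun \cite{TZ} proved that strong detonations of the reacting Navier--Stokes equations are nonlinearly stable under an Evans function condition, which holds at small amplitude (see also \cite{TT}). They proved also that a generic loss of stability gives rise to small time-periodic, or galloping, oscillations.

Many detonations of physical interest lie far beyond this threshold. As the activation energy grows, computations show period doubling and chaos \cite{RAP}, and then long episodes in which the reaction separates from the leading shock. He and Lee \cite{HL} proposed that the instability can destroy the wave altogether; see \cite{SQ} for a further discussion of failure and re-ignition. In this regime there is no stable wave to perturb, and two basic questions arise. Can a finite amount of energy start a detonation? Can a detonation, once started, sustain itself forever? Both have been studied extensively by asymptotics and computation \cite{ZLMS,EQS,Cl}. Rigorous answers are known for a scalar model of combustion \cite{Li1}. For the Navier--Stokes equations, the large-data theory \cite{Ch,Li2} concerns a finite mass of reactant, so that no front can persist.

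In this paper we answer both questions affirmatively for the system studied in \cite{TZ}, when the heat release is large. We show that \emph{a localized disturbance whose energy passes a threshold becomes a detonation and remains one, however unstable the steady detonation may be.} To our knowledge, this is the first proof of initiation, and the first proof of self-sustained propagation in the strongly unstable regime, for these equations.

\subsection{The reacting Navier--Stokes equations}

In Lagrangian coordinates, the equations for a one-step reaction are
\be\label{rNS}
\left\{\begin{aligned}
\tau_t-u_x&=0,\\
u_t+p_x&=(\nu\tau^{-1}u_x)_x,\\
E_t+(pu)_x&=\big(qd\tau^{-2}z_x+\kappa\tau^{-1}T_x+\nu\tau^{-1}uu_x\big)_x,\\
z_t+k\phi(T)z&=(d\tau^{-2}z_x)_x.
\end{aligned}\right.
\ee
The unknown $U=(\tau,u,T,z)$ consists of specific volume, velocity, temperature and mass fraction of reactant. The transport coefficients $\nu,\kappa,d$, the rate $k$ and the heat release $q$ are positive constants. The gas is ideal, and we choose units in which the ambient state is $U_+=(1,0,1,1)$ and
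$$
p=T/\tau,\qquad E=cT+\tfrac12u^2+qz,\qquad \Gamma:=1/c=\gamma-1.
$$
The ambient sound speed is $\sqrt\gamma$. The Chapman--Jouguet speed, the least speed of a steady detonation \cite{CF}, is
$$
D_{CJ}=\sqrt{\tfrac12(\gamma^2-1)q+\gamma}+\sqrt{\tfrac12(\gamma^2-1)q}\ \sim\ \sqrt{2(\gamma^2-1)q}\qquad(q\to\infty).
$$

We work in a tube $x\ge0$ closed at one end, so that $u=T_x=z_x=0$ at $x=0$. Initial data are restrictions of smooth functions on $\R$, with $u_0$ odd and $\tau_0,T_0,z_0$ even, such that $\tau_0,T_0>0$, $0\le z_0\le1$, and $U_0-U_+$ has compact support. They generate global smooth solutions (Proposition \ref{exist}).

\subsection{Assumptions}

The following assumptions hold throughout.

\begin{ass}\label{gas}
$1<\gamma\le3$ and $\kappa\ge c\nu$.
\end{ass}

\begin{ass}\label{kin}
The ignition function $\phi$ is smooth, bounded and nondecreasing. It is zero for $T\le T_i$ and positive for $T>T_i$, where $T_i>1$. For a given constant $M$,
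\be\label{M}
qk\phi(T)\le M(T-1)^2\qquad\text{for all }T>0.
\ee
\end{ass}

\begin{rem}\rm
The classical Prandtl number $3/4$ corresponds to $\kappa=\gamma c\nu$. Condition \eqref{M} limits the rate of reaction relative to the viscous time scale. For any $q$ and $\phi$ it holds when $k$ is small, which after rescaling is the ZND regime of small dissipation. For the Arrhenius law $\phi=\exp(-\mathcal E/(T-T_i))$ it holds whenever $qk\le M\mathcal E^2$. In particular, there is no upper limit on the activation energy $\mathcal E$.
\end{rem}

Unless otherwise stated, constants depend only on $\gamma,\nu,\kappa,d,M$ and $T_i$. They do not depend on $q$, $k$, $\phi$ or the data.

\subsection{Burned mass, energy and leading edge}

The burned mass, the excess energy, the excess volume and the entropy are
$$
\begin{aligned}
m(t)&:=\int_0^\infty(1-z)\,dx, & W(t)&:=\int_0^\infty\big(c(T-\tau)+\tfrac12u^2\big)\,dx,\\
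V&:=\int_0^\infty(\tau-1)\,dx, & S(t)&:=\int_0^\infty(c\ln T+\ln\tau)\,dx.
\end{aligned}
$$
Since $T-\tau=(p-1)\tau$, the quantity $W$ is the energy in excess of that of ambient gas filling the same volume. It vanishes for a gas at rest at ambient pressure. By \eqref{rNS}, $V$ is constant and
\be\label{energy}
W'=q\,m'=q\int_0^\infty k\phi(T)z\,dx\ \ge0.
\ee
We measure the size of the data by any number $r\ge1$ such that
\be\label{r}
U_0=U_+\ \text{ on }[r,\infty),\qquad |V|\le r,\qquad S(0)\ge-r.
\ee
The kinetics enter through the induction time
$$
t_*:=\big(qk\phi(2T_i)\big)^{-1}.
$$
With $\Phi(\xi):=\xi-1-\ln\xi$, the distance to the ambient state is measured by the relative entropy
$$
\eta:=\tfrac12u^2+\Phi(\tau)+c\,\Phi(T)+\tfrac12(1-z)^2.
$$

\begin{defi}\label{edge}
The \emph{leading edge} $Z(t)$ is the least $x\ge r$ such that
$$
\int_x^\infty e^{x'-x}\eta(x',t')\,dx'\le1\qquad\text{for all }t'\in[0,t].
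$$
\end{defi}

Thus $Z$ is nondecreasing, and the gas ahead of it has seen only an exponentially decaying disturbance.

\subsection{Results}

\subsubsection{Initiation and permanence}

Our main result is the following.

\begin{theo}\label{main}
There are constants $A,C_*,q_*$ such that the following holds for $q\ge q_*$, with $\eps_q:=C_*\ln\ln q/\ln q<\frac12$. Every solution satisfies
\be\label{upper}
m(t)\le Z(t)+C_*,\qquad \limsup_{t\to\infty}\frac{Z(t)}t\le C_*\sqrt q\,(\ln q)^8.
\ee
If, at one time $t_0\ge0$,
\be\label{crit}
W(t_0)\ge A\,(t_0+r+t_*),
\ee
then
\be\label{deto}
\liminf_{t\to\infty}\frac{m(t)}t\ge(1-\eps_q)\sqrt{\frac{\Gamma q}2},\qquad
\liminf_{t\to\infty}\frac{m(t+\sqrt t)}{Z(t)}\ge1-\eps_q.
\ee
\end{theo}

We say that a solution satisfying \eqref{deto} \emph{detonates}. The first bound in \eqref{deto} is asymptotic to $D_{CJ}/(2\sqrt{\gamma+1})$, so the burning is hypersonic. The second says that the reaction keeps up with the leading edge and is nearly complete. This distinguishes the solution from a shock followed by a slower flame.

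The case $t_0=0$ is direct initiation. A blast of size $r$ and energy at least $A(r+t_*)$ starts a detonation, whatever its shape, and no piston is needed to support it.

\subsubsection{Hot spots}

The energy need not be supplied from outside.

\begin{theo}\label{spot}
Let $T_h>T_i$, and let $q$ be sufficiently large depending also on $T_h$. Consider unburned gas at rest at ambient pressure, $z_0=1$, $u_0=0$, $\tau_0=T_0$, where $1\le T_0\le T_h$, $T_0=T_h$ on $[0,\ell]$, and $T_0=1$ on $[\ell+1,\infty)$. If $\ell$ is sufficiently large, depending also on $T_h,q,k,\phi$, then the solution detonates.
\end{theo}

\subsubsection{Transition from deflagration to detonation}

If \eqref{crit} fails for every $t_0$, then \eqref{energy} bounds $m$. This gives a dichotomy.

\begin{cor}\label{gap}
For $q\ge q_*$, every solution either detonates or satisfies
$$
\limsup_{t\to\infty}\frac{m(t)}t\le\frac Aq.
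$$
\end{cor}

The Rankine--Hugoniot relations exclude \emph{steady} combustion waves into $U_+$ with speeds between $\gamma/D_{CJ}$ and $D_{CJ}$. Corollary \ref{gap} gives a gap of this kind for \emph{all} localized solutions. In particular, a flame in a closed tube which maintains a mean burning rate above $A/q$ for long enough must end as a detonation, although $A/q$ is a small fraction of the sound speed.

We complement this with solutions that display both regimes. A \emph{shock--flame pattern} is a function
$$
\bar U(x,t)=U^{\rm f}(x-st)+U^{\rm s}(x-\sigma t)-U_1,\qquad 0<s<\sigma.
$$
Here $U^{\rm s}$ is an inert viscous shock joining $U_1=(\tau_1,u_1,T_1,1)$ to $U_+$, and $U^{\rm f}$ is a subsonic traveling wave of \eqref{rNS} joining burned gas at rest, $(\tau_b,0,T_b,0)$, to $U_1$. This is the classical flow driven by a flame from a closed end \cite{CF}.

Fix smooth, bounded, nondecreasing functions $\hat\phi$ and $\phi_1$ that vanish exactly on $(0,\frac12]$ and $(0,T_i]$, respectively, and take $M=1$.

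\begin{theo}\label{ddt}
Let $u_1>0$ satisfy $u_1^2>3A$. For all large $q$ there are $k>0$, $T_b\sim\Gamma q/\gamma$, and a shock--flame pattern for the ignition function $\hat\phi(T/T_b)$, with gas velocity $u_1$ and flame speed $s=O(1/q)$. For the ignition functions
$$
\phi(T)=\hat\phi(T/T_b)+\mu\,\phi_1(T),\qquad\mu>0,
$$
there are solutions $U^\mu$ which detonate for all small $\mu$, and which satisfy, for every fixed $t_1$,
$$
\lim_{\mu\to0}\ \sup_{x\ge0,\ 0\le t\le t_1}|U^\mu(x,t)-\bar U(x,t+t_*)|=0.
$$
\end{theo}

That is, an arbitrarily weak reactivity at low temperature turns a slow flame, after an arbitrarily long steady phase, into a detonation.

\subsection{Discussion and open problems}

The proof of Theorem \ref{main} closes a loop of three implications. Energy forces the leading edge to advance, by a virial identity. A fast edge produces entropy. Entropy forces much of the gas to be hot, so that it burns and releases more energy. Only integral quantities appear, and we need no uniform pointwise bounds behind the edge.

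The second implication, Proposition \ref{key}, is the main new estimate. An edge of mean speed $D$ produces entropy at least $(2c-o(1))\ln D$ per unit mass. This equals, to leading order, the entropy jump across a strong shock of speed $D$. The exact constant is what yields nearly complete combustion and the power $\sqrt q$ in \eqref{upper}.

Several ingredients are classical. The virial identity is a form of the one used by Sideris \cite{Si} to prove breakdown of smooth Euler flows. The formula for $\tau$ in Lemma \ref{vol} is that of Kazhikhov and Shelukhin \cite{KS}. The use of relative entropy with a boundary chosen according to the solution is in the spirit of \cite{LV}. Integral lower bounds on burning rates were developed for reaction--diffusion equations in \cite{CKOR}.

Our results have the following limits. The threshold $q_*$ is not computed. We do not prove that the mean speed exists or equals $D_{CJ}$, and we expect the logarithm in \eqref{upper} to be removable. The conclusions concern long-time averages, and allow temporary failures of the kind seen in \cite{HL,SQ}. In Theorem \ref{ddt} the pattern is started at age $t_*$, when it has already stored the energy required by \eqref{crit}. To follow it from a small ignition kernel would require a stability theory for flames over an induction time. This problem, and the extension to several dimensions, remain open.

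\medskip
{\bf Plan of the paper.} Section \ref{sec:bal} collects the balance laws. In Section \ref{sec:edge} we estimate the entropy produced at the leading edge. Theorems \ref{main}, \ref{spot} and \ref{ddt} are proved in Sections \ref{sec:main}, \ref{sec:spot} and \ref{sec:ddt}.

\section{Balance laws}\label{sec:bal}

We assume $q\ge1$, and write $y:=1-z$ and $\omega:=k\phi(T)z$. Integrals without limits are over $x\ge0$.

\subsection{Entropy identities and global existence}

The temperature and the burned fraction satisfy
$$
cT_t+pu_x=(\kappa\tau^{-1}T_x)_x+\nu\tau^{-1}u_x^2+q\omega,\qquad y_t=(d\tau^{-2}y_x)_x+\omega.
$$
Define the dissipation and its integrals by
$$
\varrho:=\frac{\nu u_x^2}{\tau T}+\frac{\kappa T_x^2}{\tau T^2}+\frac{d\,y_x^2}{\tau^2},\qquad
\cD(t):=\int\varrho\,dx,\qquad\Sigma(t):=\int_0^t\cD\,dt',
$$
and let $\zeta:=\kappa\Phi(T)+\frac12\nu u^2$, so that $\zeta\le C\eta$. A direct computation gives
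\be\label{rel}
\eta_t+F_x=-\varrho+G,\qquad F:=(p-1)u-\tau^{-1}\zeta_x-d\tau^{-2}yy_x,
\ee
where $G:=\omega\,(q(1-T^{-1})+y)$. By \eqref{M},
\be\label{G}
0\le G\le2M(T-1)^2.
\ee
Similarly,
$$
S'=\int\Big(\frac{\nu u_x^2}{\tau T}+\frac{\kappa T_x^2}{\tau T^2}+\frac{q\omega}T\Big)dx\ge0,\qquad
\frac{d}{dt}\int\frac{y^2}2\,dx+\int\frac{d\,y_x^2}{\tau^2}\,dx\le m'.
$$
Since $\int y_0^2\,dx\le m(0)$, these imply
\be\label{SigS}
\Sigma(t)\le S(t)-S(0)+m(t).
\ee

\begin{prop}\label{exist}
There is a unique global smooth solution. On each bounded time interval, $\tau$ and $T$ are bounded above and away from zero, $0\le z\le1$, and $U-U_+$ and its derivatives are $O(e^{-ax})$ for every $a>0$.
\end{prop}

\begin{proof}
For an inert gas on the line, global existence with these bounds on $\tau$ and $T$ is the theorem of Kazhikhov \cite{Ka,KS}. It is extended to a finite mass of reactant in \cite{Ch,Li2}. We indicate why $z\to1$ at infinity makes no difference on bounded time intervals. In this proof, constants may depend on everything.

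As $\phi$ is bounded and vanishes near $T=1$, we have $0\le\omega\le C\min(1,\eta)$ and $G\le C\eta$. So \eqref{rel} and Gronwall's lemma bound $\int\eta\,dx+\Sigma$, and $\omega$ is bounded in $L^\infty_t(L^1\cap L^\infty)$. Kazhikhov's bounds on $\tau$ use this entropy bound and the mass and momentum equations. The maximum principle bounding $T$ from below uses only that $\omega\ge0$. His $H^1$ estimates for $(\tau,u,T)$ are unaffected by a heat source bounded in $L^\infty_tL^2$. The equation for $z$ is then linear and uniformly parabolic. Higher regularity follows by differentiation. Finally, $U-U_+$ solves a homogeneous linear hyperbolic--parabolic system with smooth bounded coefficients, and weighted energy estimates give the decay.
\end{proof}

We use the elementary inequalities
\be\label{elem}
|\xi-1|\le\Phi(\xi)+\sqrt{2\Phi(\xi)},\qquad|\ln\xi|\le\Phi(\xi)+\sqrt{2\Phi(\xi)}.
\ee
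With Definition \ref{edge} and the Cauchy--Schwarz inequality, they give
\be\label{tail}
\int_Z^\infty\big(1+(x-Z)^2\big)\big(|\tau-1|+|T-1|+|\ln\tau|+|\ln T|+y\big)\,dx\le C.
\ee
In particular $m\le Z+C$, which is the first bound in \eqref{upper}.

\subsection{The virial identity}

Let $Y(x,t):=\int_0^x\tau\,dx'$ be the position of particle $x$, and set
$$
J(t):=\frac12\int(1-\tau)Y^2\,dx.
$$

\begin{lem}\label{virial}
We have $J'=\int Yu\,dx$, $\ J''\ge\Gamma W$, and $\ J\le\frac13Z^3+CrZ^2$.
\end{lem}

\begin{proof}
Since $Y_t=u$ and $Y_x=\tau$, integration by parts gives
$$
J'=\int\big(\tau Yu+(1-\tau)Yu\big)\,dx=\int Yu\,dx,
$$
$$
J''=\int\big(u^2+\tau(p-1)-\nu u_x\big)\,dx=\int(u^2+T-\tau)\,dx.
$$
The last integral is at least $\Gamma W$, because $\Gamma\le2$. By \eqref{tail}, $|Y-x-V|\le C$ for $x\ge Z$. As $|V|\le r\le Z$, the region $x\ge Z$ contributes at most $CZ^2$ to $J$. The region $x\le Z$ contributes at most $\frac12ZY(Z)^2-\frac16Y(Z)^3\le\frac13Z^3+CrZ^2$.
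\end{proof}

\subsection{The entropy budget}

Let $h(t)$ be the measure of $\{x\le Z(t):T(x,t)\ge2T_i\}$.

\begin{lem}\label{budget}
For every $B\ge1$,
\be\label{bud}
\Sigma\le c\,h\ln B+W/B+CZ,\qquad h\le\min\big(Z,\ m+t_*W'\big).
\ee
\end{lem}

\begin{proof}
By \eqref{r} and \eqref{tail}, $\int_0^Z\tau\,dx\le CZ$ and $\int_0^ZT\,dx\le\Gamma W+CZ$. On $[0,Z]$ we use $\ln\tau\le\tau$ and
$$
\ln T\le\ln(2T_i)+\mathbf 1_{\{T\ge2T_i\}}\ln B+T/B.
$$
With \eqref{tail}, this gives $S\le c\,h\ln B+W/B+CZ$. The first bound follows from \eqref{SigS}, since $-S(0)+m\le CZ$. For the second, write $1=y+z$ and note that $\int z\mathbf 1_{\{T\ge2T_i\}}\,dx\le t_*W'$ by \eqref{energy}.
\end{proof}

\section{Entropy production at the leading edge}\label{sec:edge}

In this section we use only the first condition in \eqref{r}.

\begin{prop}\label{key}
Let $t>0$, $L:=Z(t)-r-1$ and $D:=L/t$. There is a constant $C$ such that, if $D\ge C$,
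\be\label{keyineq}
\Sigma(t)\ge c\,L\,\big(2\ln D-16\ln\ln D-C\big).
\ee
\end{prop}

We first construct a boundary ahead of which $\tau$ stays close to $1$, even though $u$ and $T$ may be large. We then estimate the speed of this boundary by a Hardy inequality.

\subsection{The moving boundary}

Let $a$ be a large parameter. Constants below are independent of $a$. Set
$$
\delta:=(\ln a)^{-2},\qquad N_*:=a\delta^6,\qquad N(x,t):=\int_x^\infty e^{a(x'-x)}\eta(x',t)\,dx'.
$$
Then
\be\label{Nx}
-N_x=\eta+aN,\qquad N(x',t)\le e^{-a(x'-x)}N(x,t)\quad\text{for }x'\ge x.
\ee
Let $\xi(t)$ be the least $x\ge r$ with $N(x,t)\le N_*$. Then $\xi(0)=r$. The function $\xi$ is locally Lipschitz, since $N_x\le-aN_*$ where $N=N_*$. Define
$$
P(t):=at+\delta\Sigma(t),\qquad X(t):=P(t)+\max_{0\le t'\le t}\big(\xi(t')-P(t')\big).
$$
Thus $X$ is locally Lipschitz, $X(0)=r$, $X\ge\xi$, and $X-P$ is nondecreasing. If $t>0$ and $N(X(t),t)<N_*$, then $X(t)>\xi(t)$, and the maximum is locally constant. Hence
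\be\label{refl}
X'=P'=a+\delta\cD\qquad\text{whenever }N(X(t),t)<N_*.
\ee
Let $\Omega:=\{(x,t):x\ge X(t)\}$. If $(x,t)\in\Omega$ and $t'\le t$, then $(x,t')\in\Omega$, and \eqref{Nx} gives
\be\label{past}
N(x,t')\le N_*e^{-a(x-X(t'))}\le N_*e^{-a(P(t)-P(t'))}.
\ee
Since $N_*e^{-a}\le1$, the first inequality shows that
\be\label{ZX}
Z(t)\le X(t)+1.
\ee

\subsection{Pointwise bounds}

Let $\chi$ be the indicator function of $\{\zeta>1\}$.

\begin{lem}\label{pt}
Suppose that, at some time, $\tau\le1+\delta$ on $[x,\infty)$. Then on this half-line
\be\label{zx}
\zeta_x^2\le C\varrho\,(\zeta+\zeta^2),\qquad
\zeta_x^2\le\varrho\,\big((1+3\delta)\Gamma\zeta\eta+C\eta/\delta\big),
\ee
\be\label{zsup}
\zeta\le C\big(N\cD+\sqrt{N\cD}\big),\qquad\chi\zeta\le CN\cD.
\ee
\end{lem}

\begin{proof}
We have $\zeta_x=\kappa(T-1)T_x/T+\nu uu_x$. By the Cauchy--Schwarz inequality,
$$
\zeta_x^2\le\tau\varrho\,\big(\kappa(T-1)^2+\nu Tu^2\big).
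$$
With \eqref{elem}, this gives the first bound in \eqref{zx}. Writing $\Phi=\Phi(T)$, we also obtain from \eqref{elem}
$$
(T-1)^2\le(1+\delta)\Phi^2+4\Phi/\delta,\qquad T\le(1+\delta)\Phi+2/\delta.
$$
The second bound in \eqref{zx} follows, because $\kappa\ge c\nu$ implies
$$
\zeta\eta\ge c\kappa\Phi^2+\tfrac12(\kappa+c\nu)\Phi u^2\ge c\,(\kappa\Phi^2+\nu\Phi u^2).
$$
Finally, let $\zeta^*:=\sup_{[x,\infty)}\zeta$. Then
$$
(\zeta^*)^2\le\Big(\int_x^\infty|\zeta_x|\,dx'\Big)^2\le C\cD\int_x^\infty(\zeta+\zeta^2)\,dx'\le C\cD N(x)(1+\zeta^*).
$$
This proves \eqref{zsup} at $x$. The same argument applies at every point to the right of $x$.
\end{proof}

\begin{lem}\label{vol}
If $a$ is large, then $|\tau-1|\le\delta$ in $\Omega$.
\end{lem}

\begin{proof}
At $t=0$ we have $\tau=1$ in $\Omega$. By continuity, it suffices to assume the bound up to some time and improve it there to $\delta/2$. Let $(x,t)\in\Omega$ lie in this time range, and put $\Pi:=\int_x^\infty u\,dx'$. By \eqref{past} and $P'\ge\delta\cD$,
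\be\label{small}
\sup_{t'\le t}|\Pi(x,t')|\le\sqrt{2N_*/a}=\sqrt2\,\delta^3,\qquad
\int_0^tN(x,t')\cD(t')\,dt'\le\frac{N_*}{a\delta}=\delta^5.
\ee
The momentum equation gives $(\Pi+\nu\ln\tau)_t=p-1$. So $\Theta:=\tau e^{\Pi/\nu}$ solves $\nu\Theta_t+\Theta=Te^{\Pi/\nu}$ with $\Theta(x,0)=1$. Therefore
$$
\Theta(x,t)-1=\frac1\nu\int_0^te^{-(t-t')/\nu}\big(Te^{\Pi/\nu}-1\big)(x,t')\,dt'.
$$
By \eqref{elem} and \eqref{zsup}, $|T-1|\le C\big(N\cD+(N\cD)^{1/4}\big)$. H\"older's inequality and \eqref{small} give $|\Theta-1|\le C\delta^{5/4}$. Hence $|\tau-1|\le C\delta^{5/4}\le\delta/2$ for $a$ large.
\end{proof}

In particular, \eqref{zx} and \eqref{zsup} hold throughout $\Omega$.

\subsection{Flux bounds}

\begin{lem}\label{flux}
In $\Omega$,
$$
N_t\le(1+2\delta)|\zeta_x|+C\sqrt{\eta\varrho}+C(a+\delta\cD)|N_x|.
$$
\end{lem}

\begin{proof}
Fix $(x,t)\in\Omega$ and let $w(x'):=e^{a(x'-x)}$. By \eqref{rel},
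\be\label{Nt}
N_t=F(x)+\int_x^\infty w\,(aF-\varrho+G)\,dx'.
\ee
Since $N\le N_*$ in $\Omega$, \eqref{zsup} gives
$$
\chi\zeta\le Ca\delta\cD,\qquad\chi\sqrt\zeta\le C(a+\delta\cD).
$$
From \eqref{G}, \eqref{elem} and Lemma \ref{vol} we deduce
\be\label{conv}
\begin{aligned}
|(p-1)u|&\le C(\eta+\chi\zeta^{3/2})\le C(a+\delta\cD)\eta,\\
G&\le C(\eta+\chi\zeta^2)\le Ca(a+\delta\cD)\eta.
\end{aligned}
\ee
Also $|d\tau^{-2}yy_x|\le C\sqrt{\eta\varrho}$. As $\eta\le|N_x|$, the term $F(x)$ in \eqref{Nt} satisfies the stated bound.

For the integral in \eqref{Nt}, we use \eqref{zx} and $|1-\tau^{-1}|\le2\delta$ to write
$$
F\le-\zeta_x+C(a+\delta\cD)\eta+C\sqrt{\eta\varrho}+C\delta\chi\zeta\sqrt\varrho.
$$
The first term contributes
$$
-a\int_x^\infty w\zeta_x\,dx'=a\zeta(x)+a^2\int_x^\infty w\zeta\,dx'\le Ca|N_x|.
$$
The second term and $G$ contribute at most $C(a+\delta\cD)aN$. For the third, we use $Ca\sqrt{\eta\varrho}\le\varrho+Ca^2\eta$ and the term $-\varrho$ in \eqref{Nt}. For the fourth, \eqref{Nx} and \eqref{zsup} give $w\chi\zeta\le CN(x)\cD$, so that
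$$
a\delta\int_x^\infty w\chi\zeta\sqrt\varrho\,dx'\le a\delta\sqrt\cD\,\Big(CN\cD\int_x^\infty w\zeta\,dx'\Big)^{1/2}\le C\delta\cD\,aN.
$$
Since $aN\le|N_x|$, the lemma follows.
\end{proof}

\subsection{A Hardy inequality}

Put $\tilde N:=N+1/a$. By \eqref{Nx}, $\eta/\tilde N^2\le(1/\tilde N)_x$, and so
\be\label{etaN}
\int_X^\infty\frac\eta{\tilde N^2}\,dx\le a.
\ee

\begin{lem}\label{hardy}
$\displaystyle H:=\int_X^\infty\frac{|\zeta_x|}{\tilde N}\,dx\le(1+3\delta)\Gamma\cD+Ca/\delta.$
\end{lem}

\begin{proof}
Integration by parts gives
$$
\int_X^\infty\frac{\zeta\eta}{\tilde N^2}\,dx\le\int_X^\infty\zeta\Big(\frac1{\tilde N}\Big)_xdx
=-\frac{\zeta(X)}{\tilde N(X)}-\int_X^\infty\frac{\zeta_x}{\tilde N}\,dx\le H.
$$
By the second bound in \eqref{zx}, the Cauchy--Schwarz inequality and \eqref{etaN},
$$
H^2\le\cD\,\big((1+3\delta)\Gamma H+Ca/\delta\big).
$$
If $H\le\Gamma\cD$ there is nothing to prove. Otherwise divide by $H$ and use $\cD/H\le c$.
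\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{key}}]
Let $\Lambda:=\ln(1+aN_*)$, so that $2\ln a-12\ln\ln a\le\Lambda\le2\ln a$. Consider
$$
I(t):=\Lambda X(t)+\int_{X(t)}^\infty\ln(1+aN)\,dx.
$$
Then $I(0)=\Lambda r$ and $I\ge\Lambda X$. For almost every $t$,
$$
I'=\big(\Lambda-\ln(1+aN(X,t))\big)X'+\int_X^\infty\frac{N_t}{\tilde N}\,dx.
$$
By \eqref{refl}, the first term is at most $\Lambda(a+\delta\cD)$. In the second we use Lemmas \ref{flux} and \ref{hardy}, together with
$$
\int_X^\infty\frac{|N_x|}{\tilde N}\,dx\le\Lambda,\qquad
\int_X^\infty\frac{\sqrt{\eta\varrho}}{\tilde N}\,dx\le\sqrt{a\cD}\le\delta\cD+a/\delta.
$$
Since $\delta\Lambda\le2/\ln a$, we obtain
$$
I'\le\Big(1+\frac C{\ln a}\Big)\Gamma\cD+Ca(\ln a)^2.
$$
Integrating and using \eqref{ZX},
$$
\Lambda L\le\Big(1+\frac C{\ln a}\Big)\Gamma\Sigma(t)+Cat(\ln a)^2.
$$
This holds for every large $a$ and every $t$. For the given $t$, choose $a=D/(\ln D)^2$. Then $at(\ln a)^2\le L$ and $\Lambda\ge2\ln D-16\ln\ln D$. As $\Lambda\le2\ln a$, we conclude that $\Gamma\Sigma(t)\ge(\Lambda-C)L$, which gives \eqref{keyineq}.
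\end{proof}

\section{Detonation: Proof of Theorem \ref{main}}\label{sec:main}

\subsection{The upper bound}

By \eqref{energy}, $W\le W(0)+q(Z+C)$. So Lemma \ref{budget} with $B=q$ gives
$$
\Sigma\le c\,h\ln q+CZ+W(0)/q.
$$
We combine this with Proposition \ref{key}. There are constants $C_1,D_1$ such that
$$
\psi(D):=2\ln D-16\ln\ln D-C_1
$$
is increasing and at least $1$ on $[D_1,\infty)$, and such that, as $t\to\infty$,
\be\label{hot}
h(t)\ln q\ge(1-o(1))\,\psi\big(Z(t)/t\big)\,Z(t)\qquad\text{whenever }Z(t)\ge D_1t.
\ee
Since $h\le Z$, at all large times either $Z/t<D_1$ or $\psi(Z/t)\le\ln q+1$. This proves \eqref{upper}. In particular $Z$, $m$ and $W$ are $O(t)$.

\subsection{Persistence of the energy}

\begin{lem}\label{induct}
There is a constant $A_1$ with the following property. Let $A_0\ge A_1$, $q\ge3A_0+2c$ and $n\ge\max(r,A_0t_*)$. If $W(n)\ge A_0n$, then $W(3n)\ge3A_0n$.
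\end{lem}

\begin{proof}
Constants in this proof do not depend on $A_0$. Write $W(n)=en$, with $e\ge A_0$. By \eqref{r}, $Y\le2r$ on $[0,r]$ at $t=0$, and
$$
W(0)\ge\tfrac12\int u_0^2\,dx-2cr.
$$
Since $W$ is nondecreasing and $r\le n$, it follows that
$$
W(0)\ge-2cn,\qquad J(0)\ge-Cn^3,\qquad|J'(0)|\le Cn^2\sqrt{e+2c}.
$$
We integrate $J''\ge\Gamma W$ twice, using $W\ge en$ on $[n,2n]$. For $A_1$ large,
$$
J(2n)\ge n^3\big(\tfrac12\Gamma e-C\sqrt{e+2c}-C\big)\ge\tfrac14\Gamma A_0n^3.
$$
Lemma \ref{virial} gives $J\le CZ^3$, so that
\be\label{Zbig}
Z(t)\ge A_0^{1/3}n/C\qquad\text{for }t\ge2n.
\ee

Suppose that $W(3n)<3A_0n$. By \eqref{energy},
$$
m(3n)\le r+(3A_0+2c)n/q\le2n.
$$
Moreover $W'(t)\le2A_0$ at some $t\in[2n,3n]$. At this time $h(t)\le2n+2A_0t_*\le4n$. Lemma \ref{budget} with $B=A_0$, and then \eqref{Zbig}, give
$$
\Sigma(t)\le4cn\ln A_0+3n+CZ(t)\le CZ(t).
$$
On the other hand, for $A_1$ large, \eqref{Zbig} shows that $L\ge Z(t)/2$ and $D\ge A_0^{1/3}/C$ in Proposition \ref{key}. Hence
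$$
\Sigma(t)\ge\tfrac12c\,Z(t)\ln\big(A_0^{1/3}/C\big).
$$
These bounds are incompatible when $A_1$ is large.
\end{proof}

Fix $A_0\ge\max(1,A_1)$ such that $\Gamma A_0/6>D_1^3$. Set $A:=A_0^2$ and take $q_*\ge3A_0+2c$. If \eqref{crit} holds, then $n:=A_0(t_0+r+t_*)$ satisfies the hypotheses of Lemma \ref{induct}. By induction, $W(3^jn)\ge A_03^jn$ for all $j\ge0$. By monotonicity,
\be\label{linear}
W(t)\ge A_0t/3\qquad\text{for all }t\ge n.
\ee

\subsection{Speed and completeness of combustion}

Let $D_-:=\liminf_{t\to\infty}Z(t)/t$, which is finite. Lemma \ref{virial} implies
\be\label{cube}
\frac{D_-^3}3\ge\liminf_{t\to\infty}\frac{J(t)}{t^3}\ge\frac\Gamma6\,\liminf_{t\to\infty}\frac{W(t)}t.
\ee
By \eqref{linear}, $D_-^3\ge\Gamma A_0/6>D_1^3$. Thus \eqref{hot} applies at all large times. Put $b:=\psi(D_-)/\ln q$.

Since $W=O(t)$, each interval $[t,t+\sqrt t]$ contains a time $t'$ with $W'(t')=O(\sqrt t)$. By \eqref{bud} and \eqref{hot} at $t'$, and the monotonicity of $m$ and $Z$,
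\be\label{frac}
m(t+\sqrt t)\ge h(t')-O(\sqrt t)\ge(b-o(1))Z(t).
\ee
Therefore $\liminf m/t\ge bD_-$, and $\liminf W/t\ge qbD_-$. Inserting this in \eqref{cube},
\be\label{loop}
D_-^2\ge\tfrac12\Gamma q\,b.
\ee
We use \eqref{loop} twice. Since $b\ge1/\ln q$, it first gives $D_-^2\ge\Gamma q/(2\ln q)$. For $q_*$ large, the monotonicity of $\psi$ then gives
$$
b\ge1-C\ln\ln q/\ln q.
$$
By \eqref{frac}, this is the second bound in \eqref{deto}. Using \eqref{loop} again, $\liminf m/t\ge b^{3/2}\sqrt{\Gamma q/2}$, which is the first. \qed

\section{Hot spots: Proof of Theorem \ref{spot}}\label{sec:spot}

Here $C_h$ denotes constants that may depend also on $T_h$, and $O(1)$ denotes quantities bounded independently of $\ell$. The data satisfy
$$
W(0)=m(0)=0,\qquad0\le V\le(T_h-1)(\ell+1),\qquad S(0)\ge(c+1)\ell\ln T_h.
$$
So $r=T_h(\ell+1)$ satisfies \eqref{r}. Let $\ell\ge\max(1,t_*)$, and suppose that \eqref{crit} fails at $t_0=\ell$. Then $W\le C_h\ell$ and $m\le C_h\ell/q$ for $t\le\ell$. The inequality $\ln\xi\le\xi-1$ gives $S\le W+(c+1)V$, and hence $\Sigma(\ell)\le C_h\ell$ by \eqref{SigS}.

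Choose $T'\in(T_i,T_h)$ and $\beta>0$ such that
\be\label{beta}
(1+2\beta)(c\ln T'+\ln T_h)<(c+1)\ln T_h.
\ee
For the rest of this proof, define $Z$ with $\ell+1$ in place of $r$. Proposition \ref{key} and \eqref{tail} still apply. If $\alpha\in(0,1)$ is small, depending on $T_h$, and $\ell$ is large, then
$$
Z(\alpha\ell)\le(1+2\beta)\ell.
$$
Indeed, otherwise $L\ge\beta\ell$ and $D\ge\beta/\alpha$, and \eqref{keyineq} gives $C_h\ge c\beta\ln(\beta/\alpha)$.

There is a time $t\le\alpha\ell$ with $m'(t)\le C_h/\alpha$. At this time the set $\{T\ge T'\}$ has measure at most
$$
m+\frac{m'}{k\phi(T')}\le\frac{C_h\ell}q+O(1).
$$
By \eqref{tail}, we also have $\int_0^Z\tau\,dx\le T_hZ+C$ and $\int_0^ZT\,dx\le C_h\ell$. On $[0,Z]$ we use
$$
\ln T\le\ln T'+\mathbf 1_{\{T\ge T'\}}\ln q+T/q,\qquad\ln\tau\le\ln T_h+\tau/T_h-1.
$$
It follows that
$$
S(t)\le(1+2\beta)\ell\,(c\ln T'+\ln T_h)+C_h\ell\,\frac{\ln q}q+O(1).
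$$
By \eqref{beta}, this is less than $S(0)$ if first $q$ and then $\ell$ are chosen large. That contradicts $S'\ge0$. So \eqref{crit} holds, and Theorem \ref{main} applies. \qed

\section{Transition: Proof of Theorem \ref{ddt}}\label{sec:ddt}

The velocity $u_1$ determines a gas-dynamical shock from $U_1$ to $U_+$, with speed $\sigma>\sqrt\gamma$ and pressure $p_1=1+\sigma u_1$. By Gilbarg's theorem \cite{Gi}, it has a viscous profile $U^{\rm s}$, which converges exponentially to its endstates. This profile does not depend on $q$. In this section, constants may depend also on $u_1$, $\hat\phi$ and $\phi_1$.

\subsection{The flame}

We use the flame speed $s$ as a small parameter. The Rankine--Hugoniot relations with burned gas at rest are
$$
\tau_b=\tau_1+u_1/s,\qquad T_b=(p_1-su_1)\tau_b,\qquad q=c(T_b-T_1)+p_1u_1/s-\tfrac12u_1^2.
$$
Every large $q$ is attained for some small $s$, and
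\be\label{qs}
qs\to(c+1)p_1u_1,\qquad q/T_b\to c+1\qquad(s\to0).
\ee

\begin{lem}\label{flame}
For small $s$ there is $k=O(s)$ such that \eqref{rNS}, with ignition function $\hat\phi(T/T_b)$, has a traveling wave $U^{\rm f}$ of speed $s$ with these endstates. It converges exponentially at both ends, and $0\le z\le1$.
\end{lem}

\begin{proof}
Put $k=\lambda s$ and $f:=y+dy'/(s\tau^2)$. With $u=u_1-s(\tau-\tau_1)$, the traveling-wave equations are
\be\label{tw}
\left\{\begin{aligned}
\nu s\tau'&=\tau\big(p_1-s^2(\tau-\tau_1)\big)-T,\\
\kappa T'&=-s\tau\big(c(T-T_1)+p_1(\tau-\tau_1)-\tfrac12s^2(\tau-\tau_1)^2-qf\big),\\
f'&=-\lambda\hat\phi(T/T_b)(1-y),\\
dy'&=s\tau^2(f-y).
\end{aligned}\right.
\ee
In the variables $v=\tau/\tau_b$ and $\theta=T/T_b$, they become
\be\label{sf}
\begin{aligned}
s\nu v'&=p_1(v-\theta)+O(s), & \kappa\theta'&=-u_1v\big(c\theta+v-(c+1)f\big)+O(s),\\
s\,dy'&=(u_1+s\tau_1)^2v^2(f-y), & f'&=-\lambda\hat\phi(\theta)(1-y),
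\end{aligned}
\ee
with smooth error terms. We match two orbits at $\theta=\frac12$.

\emph{The unburned side.} Take $f=0$. The point $(\tau_1,T_1)$ is a saddle of the first two equations in \eqref{tw}, and one branch of its stable manifold lies in $\tau>\tau_1$, $T>T_1$. Follow this branch as $x$ decreases. While $\tau\le\tau_b$, it stays in that quadrant and $T$ increases. The first equation in \eqref{sf} is contracting in this direction, so $v-\theta=O(s)$. The branch therefore reaches $\theta=\frac12$, at a value $v=v_s$ which tends to $\frac12$ and does not depend on $\lambda$. Along the branch, every solution $y$ of the last equation in \eqref{tw} decays exponentially as $x\to+\infty$.

\emph{The burned side for $s=0$.} The critical manifold $\{v=\theta,\ y=f\}$ of \eqref{sf} is normally hyperbolic for $\theta>0$. It is repelling in $v$ and attracting in $y$. The reduced flow is
$$
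\theta'=-\beta\theta(\theta-f),\qquad f'=-\lambda\hat\phi(\theta)(1-f),\qquad\beta:=(c+1)u_1/\kappa.
$$
Its saddle $(1,1)$ has an unstable branch in $f<\theta<1$. For $\frac12<\theta<1$, this branch is a graph with
$$
\frac{df}{d\theta}=\frac{\lambda\hat\phi(\theta)(1-f)}{\beta\theta(\theta-f)}.
$$
Let $f_*(\lambda)$ be the limit of $f$ as $\theta\downarrow\frac12$. Since $df/d\theta\ge\lambda\hat\phi/\beta$, we have $f_*<0$ for large $\lambda$. On the other hand, for $0<\rho\le\frac12$, we have $df/d\theta\le2\lambda\hat\phi/(\beta\rho)$ wherever $\theta-f\ge\rho$. So, where $2\lambda\hat\phi<\beta\rho$, the difference $\theta-f$ cannot increase beyond $\rho$ as $\theta$ decreases. With $\rho=\frac14$, this gives $f_*\ge\frac14$ for small $\lambda$. Since $\hat\phi(\frac12)=0$, the same bound shows that $f$ varies little near $\theta=\frac12$, locally uniformly in $\lambda$. Hence $f_*$ is continuous. We can thus choose an interval $[\lambda_-,\lambda_+]$ on which $f_*\le\frac14$, with $f_*(\lambda_-)>0>f_*(\lambda_+)$. For $\lambda$ in this interval, the branch crosses $\theta=\frac12$ transversally.

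\emph{Matching.} By Fenichel's theorem \cite{Fe}, compact pieces of the critical manifold and their unstable fibers persist for small $s$, with $C^1$ dependence on $(s,\lambda)$. At $s=0$ the fibers are parallel to the $v$-axis. The two-dimensional unstable manifold of the burned state is the union of the fibers over the perturbed branch. It therefore contains a point with $(\theta,v)=(\frac12,v_s)$, whose $f$-coordinate is continuous in $\lambda$ and tends uniformly to $f_*(\lambda)$ as $s\to0$. This coordinate vanishes for some $\lambda\in[\lambda_-,\lambda_+]$, and the two orbits then join.

Place the junction at $x=0$. On $x\le0$, the pair $g=1-f$, $z=1-y$ solves the linear cooperative system $g'=\lambda\hat\phi(\theta)z$, $dz'=s\tau^2(g-z)$. Its solutions decaying at $-\infty$ are multiples of a positive one, and $g(0)=1$. So $z>0$ and $g$ increases. As $z$ is an average of earlier values of $g$, also $z\le1$. On $x\ge0$, $y$ decreases monotonically to $0$.
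\end{proof}

\subsection{The two phases}

Fix $q\ge q_*$ so large that Lemma \ref{flame} applies, $T_b/2$ exceeds both $2T_i$ and the temperatures in $U^{\rm s}$, and
\be\label{enough}
qs>A(2\sigma+1).
\ee
The last condition can be met by \eqref{qs}, since $p_1u_1>\sigma u_1^2>3A\sigma$. As $qk=O(1)$ and $T_b\to\infty$, we may also assume that $qk\hat\phi(T/T_b)\le\frac12(T-1)^2$. Then Assumption \ref{kin} holds with $M=1$ for small $\mu$, and
$$
t_*=\big(\mu qk\phi_1(2T_i)\big)^{-1}\to\infty\qquad(\mu\to0).
$$

Let $\tilde U$ be $\bar U(x,t+t_*)$, cut off smoothly so as to equal the burned state near $x=0$ and $U_+$ for $x\ge2\sigma t_*$. On bounded time intervals, the change is exponentially small in $t_*$. Let $U^\mu$ be the solution with data $\tilde U(\cdot,0)$.

\emph{The flame phase.} On $[0,t_1]$, the function $\tilde U$ takes values in a fixed compact set of states and has uniformly bounded derivatives. It solves \eqref{rNS} up to two errors. One comes from the cutoffs and the overlap of the two profiles, and is exponentially small in $t_*$. The other is the additional reaction $\mu k\phi_1(T)z$, which has size $O(\mu)$ on an interval of length $O(t_*)$. The total error is thus $O(\sqrt\mu)$ in $H^2$. The standard $H^2$ energy estimate for the difference \cite{Kaw}, with Gronwall's lemma, gives $U^\mu-\tilde U=O(\sqrt\mu)$ in $H^2$, uniformly on $[0,t_1]$. This proves the stated convergence.

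\emph{The detonation phase.} At $t=0$, replacing the two profiles by jumps changes $V$, $W$ and $S$ by $O(1)$ as $\mu\to0$. The Rankine--Hugoniot relations then give
$$
V=O(1),\qquad W(0)=qst_*+O(1).
$$
Both the shocked and the burned gas have higher entropy than $U_+$, so $S(0)$ is bounded below. Thus $r=2\sigma t_*$ satisfies \eqref{r} for small $\mu$. By \eqref{enough}, condition \eqref{crit} holds with $t_0=0$, and $U^\mu$ detonates by Theorem \ref{main}. \qed

\end{document}
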